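# Many algebraic incidences force a subfield

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any field. We prove that a $K_{s,s}$-free graph defined by a polynomial equation of bounded degree, between two sets of $N$ points of $K^2$, has
$$O\Big(N^{7/5}+\max_F\min\big(N|F|,\ N^2/|F|\big)\Big)$$
edges, where $F$ runs over the finite subfields of $K$. Both terms are sharp. We deduce Hrushovski's proposed dichotomy between modularity and pseudofinite subfields for coherent subsets of a field. We also obtain an Elekes–Szabó theorem over every field.

## 1. Introduction

Bourgain, Katz and Tao [BKT] showed that subfields are the only obstruction to sum-product growth in finite fields. Hrushovski [H, §5] suggested that the same should hold for arbitrary algebraic relations. In the formulation of Bays and Martin [BM, §1.1], "any failure of modularity arises from an infinite pseudofinite field". They single out a special case: if $K\cap\overline{\mathbb F}_p$ is finite, then incidence bounds and the Elekes–Szabó theorem [ES] should hold over $K$.

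### Previous results

For $K_{s,s}$-free algebraic graphs between two planar sets of size $N$, the general bound is $O(N^{3/2})$. The following improvements are known in characteristic $p$.

* Lewko [Lw], and independently Miao and Xie (see [Lw]), proved $O(N^{4/3}+N^2/p)$ for lines. Le Quang-Ham [Le] extended this to all planar algebraic graphs. These bounds give no saving once $N\ge p^2$.
* Bays and Martin [BM] proved power savings and an Elekes–Szabó theorem when $K$ has a valuation with finite residue field $\mathbb F_q$. They showed that this hypothesis is strictly stronger than finiteness of $K\cap\overline{\mathbb F}_p$. Tartarotti [T] made the incidence exponent independent of $q$, obtaining $O_q(N^{13/9})$ for lines.
* For lines over a general $\mathbb F_q$, Vinh [V] proved the bound $N^2/q+q^{1/2}N$. Jones [J] proved $O(N^{3/2-1/12838})$ under a hypothesis excluding subfields. See [M] for Cartesian products.

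### New results

For a field $K$, put
$$\Phi_K(m,n)=\max_F\ \min\big(m|F|,\ mn/|F|\big),$$
where $F$ runs over the finite subfields of $K$. In characteristic zero put $\Phi_K=0$.

**Theorem 1.** Let $K$ be any field and let $f\in K[x_1,x_2,y_1,y_2]$ have degree at most $\kappa$. Let $P,L\subset K^2$ have sizes at most $m,n$. If the graph $\{(x,y)\in P\times L:f(x,y)=0\}$ contains no $K_{s,s}$, then its number of edges is
$$O_{\kappa,s}\big(m^{3/5}n^{4/5}+m+n+\Phi_K(m,n)\big).$$

For $m=n=N$, neither $N^{7/5}$ nor $\Phi_K$ can be reduced in this uniform statement (§5). If $K\cap\overline{\mathbb F}_p=\mathbb F_q$, the bound is $O(N^{7/5}+qN)$. If $K=\mathbb F_{2^\ell}$ with $\ell$ prime, it is $O(N^{7/5}+N^2/|K|)$. Both are new even for lines.

For the dichotomy we use the setting of [H] and [BB, §2]. Let $K$ be an ultraproduct of perfect fields. Let $\delta(Y)=\operatorname{st}(\log|Y|/\log\omega)$ be coarse dimension, for a fixed infinite $\omega$. Work in a countable language in which $\delta$ is continuous, and write $\operatorname{td}$ for transcendence degree over a countable field $K_0$ of constants.

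A set $X\subset K$ is *coherent* if $\delta(a)=\operatorname{td}(a)$ for every tuple $a$ from $X$. Its *coherent closure* $\operatorname{ccl}(X)$ consists of the $w\in K$ that are algebraic over $K_0(X)$ and satisfy $\delta(w)=\operatorname{td}(w)$. Algebraic dependence makes it a pregeometry.

**Theorem 2.** Let $X\subset K$ be coherent. If $\operatorname{ccl}(X)$ is not modular, then $K$ has an internal subfield $F$ with $\delta(F)=1$. Moreover, for some independent pair $a$ from $\operatorname{ccl}(X)$, an internal set of realisations of $\operatorname{tp}(a)$ with $\delta=2$ is in finite-to-finite constructible correspondence with a subset of $F^2$.

Call an irreducible surface $Y\subset\mathbb A^3$ *group-like* if, after extending the base field, its generic point is coordinatewise interalgebraic with $(g,h,g+h)$. Here $g,h$ are independent generic points of a one-dimensional connected algebraic group.

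**Theorem 3.** Let $K$ be any field. Let $Y\subset\mathbb A^3$ be an irreducible surface over $\overline K$, of degree at most $\kappa$, that dominates all three coordinate planes and is not group-like. If $A_1,A_2,A_3\subset K$ satisfy $|A_1|,|A_2|\le n$ and $|A_3|\le n^{9/5}$, then
$$|Y\cap(A_1\times A_2\times A_3)|^2=O_\kappa\Big(|A_3|\big(n^{14/5}+\Phi_K(n^2,n^2)\big)\Big).$$

In particular, suppose that $K$ has no subfield of order between $n^{4/5}$ and $n^{6/5}$. Then $Y$ contains $O(n^{19/10})$ points of any $n\times n\times n$ grid. Also, a polynomial whose graph is such a surface takes $\Omega(n^{6/5})$ values on any $n\times n$ grid.

We do not treat relations between varieties of dimension greater than two, or coherent sets of higher-dimensional points.

### Method

The outline resembles that of [BKT]: a configuration with too many incidences should produce a subfield, and two bushes should put coordinates on it. In [BKT] the ring operations come from the equation of a line. A general $f$ offers no such operations. Instead we prove that the tangent slopes at a rich point satisfy
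$$\sigma^{1/q}=\frac{a\sigma+b}{c\sigma+d}.$$
After three slopes are normalised to $0,1,\infty$, the rest lie in $K\cap\mathbb F_q$. The two-bush argument of [BKT, §6] then identifies a large part of the configuration with part of the plane over this field.

The proof of the identity starts from Lewko's interpolation and contact method [Lw], extended to curves in [Le]. That method stops when the interpolating surface is inseparable. The main new work is the analysis of this case. The idea of finding a field in tangent directions comes from work on Zilber's trichotomy, such as [HZ].

## 2. The geometric statement and a normal form

Passing to the perfect closure does not change the finite subfields. We therefore assume that $K$ is perfect, and put $k=\overline K$. Varieties are over $k$, and powers of tuples are taken coordinatewise. Constants in $O(\cdot)$ and $\lesssim$ depend only on $\kappa$, and on $s$ where it occurs.

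Objects constructed from $f$ alone can be chosen of bounded complexity, uniformly in the field. These include components, images, normalisations, resolutions of surfaces, and open sets on which a generic property holds. This is the usual compactness argument: make the construction over an ultraproduct and apply Łoś's theorem. The interpolating surfaces $S$ below do *not* have bounded complexity, and we track their degrees explicitly.

Call an irreducible hypersurface $V\subset\mathbb A^2\times\mathbb A^2$ a *pseudoplane* if it dominates both factors and its generic point $(x,y)$ satisfies $\overline{k(x)}\cap\overline{k(y)}=k$.

**Theorem 4.** Let $V$ be a pseudoplane of degree at most $\kappa$. There are a constant $\Lambda=\Lambda(\kappa)$ and a proper closed subset $Z\subset V$ of bounded complexity with the following property. Let $E\subset(V\setminus Z)\cap K^4$ be nonempty, with $|x(E)|\le m$, $|y(E)|\le n$ and
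$$I:=|E|\ge\Lambda\,(m^{3/5}n^{4/5}+m+n).\tag{1}$$

(a) There is a subfield $F\subset K$ with $I/m\lesssim|F|\lesssim mn/I$.

(b) If $m=n=N$ and $I=\eta N^{3/2}$, then a finite-to-finite constructible relation of bounded complexity relates $\gtrsim\eta^{12}N$ points of $x(E)$ to points of $F^2$.

We first arrange that tangent directions vary. A *regular relation* is a dense open subset $U$ of an irreducible hypersurface $f=0$ such that $f_{x_2}f_{y_2}$ is nowhere zero on $U$ and, with
$$\sigma=-f_{x_1}/f_{x_2},\qquad \tau=-f_{y_1}/f_{y_2},$$
both maps $(x,\sigma),(y,\tau):U\to\mathbb A^3$ have finite fibres.

**Lemma 5.** Let $V$ be a pseudoplane defined over $K$. There are a dense open $V_0\subset V$, a regular relation $U$, and a constructible map $(x',y'):V_0\to U$ with dense image, all defined over $K$, such that the induced correspondences between $x$ and $x'$, and between $y$ and $y'$, are finite-to-finite.

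Since $K$ is perfect, this map takes $K$-points to $K$-points.

*Proof.* For general $z=(x,y)\in V$, exactly one irreducible component of the fibre over $x$ passes through $y$. Let $c(z)$ be its reduced equation, with one fixed coefficient normalised to $1$. The map $c$ is constructible over $K$. Let $X_1$ be the closure of its generic image.

At the generic point, $c$ is algebraic over $k(x)$ and nonconstant. If $\dim X_1=1$, then $c$ is also algebraic over $k(y)$, which is excluded. So $X_1$ is a surface, and $c$ is interalgebraic with $x$.

At a general $c\in X_1$, choose polynomials $g_1,g_2$ spanning the tangent plane. Then $c,g_1,g_2$ are linearly independent, $\deg g_i\le\deg c$, and $c$ is irreducible. Hence $(g_1:g_2)$ is nonconstant on the curve $c=0$. This ratio, evaluated at $y$, determines the tangent direction at $c$ of the curve $\{c'\in X_1:c'(y)=0\}$.

Let $x'$ be two coordinates of $c$ forming a separating transcendence basis of $k(X_1)$. Replace $V$ by the closure of its image under $(x',y)$, which is again a pseudoplane. Now, as $y$ moves along a component of a general fibre over $x'$, the corresponding reduced curve in the $x'$-plane has a varying tangent direction at $x'$.

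Repeat the construction with the two factors exchanged. This does not change the irreducible curves in the first plane, so the property now holds on both sides.

If the resulting equation $f$ lies in $k[x^p,y]$, replace $x$ by $x^p$, and do likewise for $y$. This preserves the property and lowers the degree in $x$ or $y$, so the process stops. Both partial gradients of $f$ are then nonzero on $V$. The functions $\sigma,\tau$ are the tangent slopes, and they vary along the fibres of $x,y$ respectively. Pass to suitable open subsets. ∎

## 3. Curves and contact

Fix a regular relation $U$. Both $(x_1,y_1,y_2)$ and $(x_1,x_2,y_1)$ are étale coordinates on $U$.

An *$x$-curve* $D$ is a component of a fibre of $x:U\to\mathbb A^2$. A *$y$-curve* $C$ is a component of a fibre of $y$. These curves are smooth. Every $z\in U$ lies on exactly one curve of each kind, and we write $C(z)$ for its $y$-curve. On $D$ we have $dy_2=\tau\,dy_1$, and on $C$ we have $dx_2=\sigma\,dx_1$.

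Call two $x$-curves *twins* if their images in the $y$-plane have the same closure. Define twin $y$-curves symmetrically. By regularity, each curve has $O(1)$ twins.

**Lemma 6.** Any $m$ $x$-curves and $n$ $y$-curves have $O(m^{1/2}n+m)$, and hence $O(n^2+m)$, intersection points. The same holds with $m,n$ exchanged.

*Proof.* An $x$-curve and a $y$-curve meet at most once. By Bézout's theorem, only $O(1)$ $x$-curves meet two given $y$-curves that are not twins. Apply Cauchy–Schwarz. ∎

Let $\overline V$ be the normalisation of the closure of $U$ in $\mathbb P^2\times\mathbb P^2$. Let $H_x,H_y$ be the pullbacks of the two line classes. For an irreducible closed surface $S\subset U$, put
$$d_S=\overline S\cdot(H_x+H_y)^2,\qquad e_S=\overline S\cdot H_x^2 .$$
Then $e_S\le d_S$, and $S$ has degree at most $d_S$ in $\mathbb A^4$. Suppose a polynomial of degrees $\alpha$ in $x$ and $\beta$ in $y$ is not identically zero on $U$. Since $H_x^3=0$, the components of its zero set satisfy
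$$\sum d_S\lesssim\alpha+\beta,\qquad \sum e_S\lesssim\beta.\tag{2}$$

We shrink $U$ in two ways.

**(A)** The singular locus of $\overline V$ has dimension at most one. Take the Stein factorisation $\overline V\to\widetilde X\to\mathbb P^2$ of $x$. Over a dense smooth open subset of $\widetilde X$, the first map is flat, and its fibres are irreducible curves in the smooth locus of $\overline V$. We assume that $U$ lies over this subset. A fibre meets $\overline S$ with intersection number $\deg(\overline S\to\widetilde X)$, taken to be zero if this map is not dominant. Hence
$$\overline S\cdot\overline D\le e_S$$
for every $S$ and every $x$-curve $D$.

**(B)** In characteristic $p$, let $q_0$ be the largest power of $p$ with $\tau\in k(x^{q_0},y)$. Since $\tau$ is nonconstant and of bounded degree on $y$-curves, $q_0=O(1)$. Let
$$U'=\{(v,y):(v^{1/q_0},y)\in U\}$$
be the relative Frobenius twist, which has étale coordinates $(v_1,y)$. Write $\tau=\tau'(x^{q_0},y)$. By maximality of $q_0$, we have $\partial\tau'/\partial v_1\ne0$. We may therefore assume that $(y,\tau'):U'\to\mathbb A^3$ is an étale morphism. We also assume that each $v_a$ satisfies an equation of bounded degree over $k[y,\tau']$ whose leading coefficient is nowhere zero on $U'$.

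For an $x$-curve $D$, let $\Sigma_D$ be the component containing $D$ of the smooth surface $y^{-1}(y(D))\subset U$. It contains $C(z)$ for all $z\in D$, and $x_1-x_1(D)$ is a local equation for $D$ in it.

Let $\mu_S(D)$ be the order of vanishing along $D$ of the restriction to $\Sigma_D$ of a local equation of $S$. It is positive exactly when $D\subset S$. It is infinite exactly when $\Sigma_D\subset S$.

**Lemma 7.**

(i) The number of $z\in D$ with $C(z)\subset S$ is $O(e_S+\mu_S(D))$.

(ii) If $S\ne S'$, then $\sum_D\min(\mu_S(D),\mu_{S'}(D))\le d_Sd_{S'}$.

*Proof.* (i) Assume that $\mu=\mu_S(D)$ is finite. Resolve the closure of $\Sigma_D$ in $\overline V$ without changing $\Sigma_D$, and let $\widetilde D$ be the strict transform of $\overline D$. This construction has bounded complexity and does not involve $S$, so $\widetilde D^2=O(1)$.

By (A), $\overline S$ is Cartier near $\overline D$. Its pullback near $\widetilde D$ is $\mu\widetilde D+R$, where $R$ is effective and does not contain $\widetilde D$. Every point being counted lies on $R$, and
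$$R\cdot\widetilde D=\overline S\cdot\overline D-\mu\widetilde D^2\le e_S+O(\mu).$$

(ii) Choose a polynomial $g$ of degree at most $d_{S'}$ that vanishes on $S'$ but not on $S$. Let $h,h'$ be local equations of $S,S'$. The minimum is the length of $\mathcal O_{\Sigma_D,D}/(h,h')$, which is a quotient of $\mathcal O_{S,D}/(g)$. Sum over $D$ and apply Bézout's theorem. ∎

## 4. The Frobenius identity

**Proposition 8.** Let $U$ be a regular relation satisfying (A) and (B), with $f$ defined over $K$. Suppose that a nonempty $E\subset U\cap K^4$ meets at most $m$ $x$-curves and at most $n$ $y$-curves, and satisfies (1) with $\Lambda$ sufficiently large. Then there are a subfield $F\subset K$ and a set $E'\subset E$ such that
$$I/m\lesssim|F|\lesssim mn/I,\qquad |E'|\gtrsim I^3/(m^2n),$$
and for every $x$-curve $D$, some Möbius map $h_D$ sends $\sigma(E'\cap D)$ into $F$.

*Proof.* The notation $o(\cdot)$ refers to $\Lambda\to\infty$. Put
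$$r=\frac Im,\qquad d=\frac{mn}I,\qquad e=\frac{mn^2}{I^2}.$$
Then $r\ge\Lambda$, and Lemma 6 gives $e\gtrsim1$ and $d\gtrsim r$. By (1),
$$\frac{ed^2}{I}=\frac{m^3n^4}{I^5}=o(1),\qquad
\frac{e^3d^2}{rI}=\Big(\frac{m^3n^4}{I^5}\Big)^2=o(1),\qquad
\frac er=\frac{d^2}I=o(1).\tag{3}$$

### Step 1. Finding one surface

For every integer $b\ge1$, there is a nonzero polynomial in $x_1,x_2,y_1$ that vanishes on all the $y$-curves meeting $E$ and has degree at most $b$ in $y_1$ and $O(n/b+1)$ in $x$. Indeed, degree $\alpha$ in $x$ provides at least $b\alpha^2/2$ coefficients, and each curve imposes $O(\alpha)$ linear conditions. The polynomial is not identically zero on $U$, because $(x,y_1)$ is étale.

Let $\varepsilon>0$ be a small constant. Implied constants are independent of $\varepsilon$ until it is fixed. Take $b=\lceil\varepsilon r\rceil$, and then $b=\lceil e/\varepsilon^2\rceil$. By (2) and (3), we obtain two families $\mathcal S,\mathcal S'$ of irreducible surfaces, each covering those $y$-curves, with
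$$\sum_{\mathcal S}d_S\lesssim\frac d\varepsilon,\qquad
\sum_{\mathcal S}e_S\lesssim\varepsilon r,\qquad
\sum_{\mathcal S'}d_S\lesssim\frac{\varepsilon^2I}{d},\qquad
\sum_{\mathcal S'}e_S\lesssim\frac e{\varepsilon^2}=o(r).$$

Suppose $\mu_S(D)=\infty$. Then $S$ determines $D$ up to twins. Also, $S$ contains infinitely many $y$-curves, so it dominates the $x$-plane and $e_S\ge1$. Thus only $O(r)=O(d)$ curves $D$ have infinite contact with a member of either family. By Lemma 6 they carry $O(d^2+n)=o(I)$ points of $E$. Discard them.

For each remaining $D$ meeting $E$, choose $S(D)\in\mathcal S$ maximising $\mu_S(D)$. Define the *weight* of $D$ to be
$$\rho(D)=|\{z\in E\cap D:C(z)\subset S(D)\}|.$$
The two parts of Lemma 7 give
$$\sum_D\big(|E\cap D|-\rho(D)\big)\lesssim\varepsilon rm+\sum_D\sum_{S\ne S(D)}\mu_S(D)
\lesssim\varepsilon I+(d/\varepsilon)^2\lesssim\varepsilon I.$$

Applying Lemma 7(i) both to $S(D)$ and to the family $\mathcal S'$ gives
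$$\rho(D)\lesssim\varepsilon r+\sum_{S'\in\mathcal S'}\min\big(\mu_{S(D)}(D),\mu_{S'}(D)\big).$$
By Lemma 7(ii), the curves with $S(D)\notin\mathcal S'$ therefore have total weight
$$\lesssim\varepsilon I+(d/\varepsilon)(\varepsilon^2I/d)\lesssim\varepsilon I.$$
The curves with $\rho(D)<r/4$ have total weight at most $I/4$.

Fix $\varepsilon$ so that the other curves have total weight at least $I/2$. By pigeonholing, there are $S\in\mathcal S\cap\mathcal S'$ and a family $\mathcal D$ of these curves, all with $S(D)=S$, whose total weight $I_1$ satisfies
$$I_1\gtrsim Id_1/d,\qquad\text{where } d_1:=d_S\lesssim d.$$
Since $S\in\mathcal S'$, we have $e_S\lesssim e=o(r)$. Lemma 7(i) and (3) now give
$$r\lesssim\rho(D)\lesssim\mu_S(D)<\infty\quad(D\in\mathcal D),\qquad
ed_1^2=o(I_1),\qquad e^3d_1^2/r=o(I_1).\tag{4}$$
We will shrink $\mathcal D$ several times, always keeping total weight $\gtrsim I_1$.

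### Step 2. The surface is highly inseparable over the $y$-plane

The surface $S$ dominates the $y$-plane, since otherwise $\mu_S(D)=\infty$ for every $D\subset S$. Write the irreducible equation of its image under $(x_1,y)$ as $G(x_1^Q,y)=0$. Here $G(\xi,y)$ satisfies $G_\xi\ne0$, and $Q$ is a power of $p$, or $Q=1$ in characteristic zero. We have
$$1\le\deg_\xi G\le d_1/Q,\qquad \deg_yG\le d_1.$$

For $D\in\mathcal D$, let $\nu(D)\ge1$ be the multiplicity of $x_1(D)^Q$ as a root of $G(\cdot,y)$ at the generic point of $y(D)$. Then $\mu_S(D)\le Q\nu(D)$.

The nonzero polynomial $\operatorname{Res}_\xi(G,G_\xi)$ has degree $O(d_1^2/Q)$. It vanishes along $y(D)$ to order at least $\nu(D)-1$, because the Sylvester matrix has at least that corank there. Hence
$$\sum_{D\in\mathcal D}(\nu(D)-1)\lesssim d_1^2/Q.$$
The curves with $\nu(D)\ge2$ thus have total weight $O(d_1^2)=o(I_1)$. Discard them. The remaining curves satisfy
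$$r\lesssim\rho(D)\lesssim Q\le d_1,\qquad I_1/Q\lesssim|\mathcal D|\lesssim I_1/r.\tag{5}$$
In particular, the characteristic is positive, $Q>q_0$, and $|\mathcal D|$ is large.

Some $G_{y_i}$ is nonzero, since otherwise $G(x_1^Q,y)$ would be a $p$th power. The resultant $\operatorname{Res}_\xi(G,G_{y_i})$ is also nonzero and of degree $O(d_1^2/Q)$. So $G_{y_i}(x_1^Q,y)$ vanishes identically on only $O(d_1^2/Q)$ curves of $\mathcal D$. Their total weight is $O(d_1^2)$, and we discard them.

On $D$ we have $G_{y_1}+\tau G_{y_2}=0$. Hence $G_{y_2}\ne0$ at a general point of each remaining $D$. At such a point $z$, the surface $S$ is smooth, with local coordinates $u=x_1-x_1(D)$ and $t=y_1-y_1(z)$, and
$$y_2\in k[[u^Q,t]].\tag{6}$$
In particular, $dy_1\wedge dy_2=0$ on $S$.

Let $S^\circ$ be the set of smooth points of $S$ at which $dx_1\wedge dy_1\ne0$. We claim that all but $O(e)$ points of each $D\in\mathcal D$ lie in $S^\circ$.

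Let $J(x,y_1)$ be the irreducible equation of the image of $S$ under the étale map $(x,y_1)$. Then $\deg_xJ\le d_1$ and $\deg_{y_1}J\le e_S$. Expanding in $x-x(D)$ shows that $J$ has its generic multiplicity along $D$ at all but $O(e)$ points of $D$.

Near such a point, factor $J$ as a local equation of $S$ times a regular function. Multiplicity is additive and upper semicontinuous, so both factors have their generic multiplicities there. Thus $S$ is smooth at the point. Its tangent plane contains the direction of $D$. Since $dy_1\wedge dy_2=0$, it also contains the direction of the $y$-curve. These two directions give $dx_1\wedge dy_1\ne0$, which proves the claim.

### Step 3. Recovering a point from a tangent direction

Define the regular function $\theta$ on $S^\circ$ by $dy_2=\theta\,dy_1$. On each $D\in\mathcal D$ we have $\theta=\tau$. From $df=0$ we get
$$dx_2=\sigma\,dx_1+\frac{f_{y_2}}{f_{x_2}}(\tau-\theta)\,dy_1.\tag{7}$$
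Substitute this into $dJ=0$. If $J_{x_2}$ vanished on $S$, then so would all partial derivatives of the irreducible polynomial $J$, which is impossible. Therefore
$$\theta=\tau+\frac{J_{y_1}f_{x_2}}{J_{x_2}f_{y_2}}.\tag{8}$$

By (6), $\theta\in k[[u^Q,t]]$. By (B), $\tau$ is a power series in $u^{q_0}$ and the local $y$-coordinates, in which the coefficient of $u^{q_0}$ is a unit. Since $Q>q_0$, the function $\tau-\theta$ has order exactly $q_0$ along $D$. Thus (7) gives
$$\operatorname{ord}_D(dx_1\wedge dx_2)=q_0.\tag{9}$$
In particular, $k(S)$ is finite and separable over $k(x)$.

Pull back the étale map $(y,\tau'):U'\to\mathbb A^3$ along $(y,\theta):S^\circ\to\mathbb A^3$. The result is étale over $S^\circ$, with bounded fibres. Each $D\cap S^\circ$ lifts to it by setting $v=x(D)^{q_0}$. Choose a component $W$ containing lifts of total weight $\gtrsim I_1$. Keep only those curves, and identify them with their lifts.

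Let $\chi:W\to\mathbb A^2$ be the coordinate $v$. Then $(\chi^{1/q_0},y)\in U$ at every point of $W$. By étaleness, $\chi$ is locally a power series in $y$ and $\theta$. Hence (6) gives
$$\chi\equiv x(D)^{q_0}\pmod{u^Q}\qquad\text{along each }D\in\mathcal D.\tag{10}$$

The map $\chi$ is nonconstant, because $|\mathcal D|$ is large. Let $Q'$ be the largest power of $p$ for which $\chi=\gamma^{Q'}$ with $\gamma\in k(W)^2$. Then $\gamma$ is regular on $W$ and $d\gamma\ne0$. Put $q=Q'/q_0$. We have, pointwise,
$$(\gamma^q,y)\in U\ \text{ on }W,\qquad \gamma^q=x\ \text{ on each }D\in\mathcal D.\tag{11}$$

### Step 4. The exponent $q$ is comparable to $Q$

First we show $q\le Q$. The field $k(W)$ is separable over $k(x_1,y)$, and $x_1^Q$ is separable over $k(y)$. So the coordinates of $\gamma^Q$ lie in the separable closure of $k(y)$. If $q>Q$, the coordinates of $\gamma^q$ are $p$th powers there. Applying $\partial/\partial y_2$ to $f(\gamma^q,y)=0$ then gives $f_{y_2}(\gamma^q,y)=0$, contrary to (11).

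For the lower bound we need degree estimates. Take a normal projective surface containing $W$ as a dense open subset, on which $x,y,\gamma$ extend to morphisms to $\mathbb P^2$. Write $H_x,H_y,H_\gamma$ for the pullbacks of the line class. Since $W\to S$ has bounded degree,
$$H_x^2\lesssim e_S,\qquad H_xH_y\lesssim d_1,\qquad H_y^2\lesssim d_1.$$

Let $\Omega$ be an irreducible curve meeting $W$ on which $J_{x_2}$ is not identically zero. On a curve, the degree of a root of a nonzero polynomial is at most the sum of the degrees of its coefficients. The equations in (B), together with (8), therefore give
$$Q'H_\gamma\cdot\Omega\lesssim H_y\cdot\Omega+\deg(\theta|_\Omega)\lesssim d_1H_x\cdot\Omega+(e_S+1)H_y\cdot\Omega.$$
Apply this to the components of the pullbacks of general lines under $x$ and under $y$. We obtain
$$H_xH_\gamma\lesssim d_1e/Q',\qquad H_yH_\gamma\lesssim d_1^2/Q'.\tag{12}$$

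For $a=1,2$, let $T_a(x,\zeta)$ be the irreducible polynomial with $T_a(x,\gamma_a)=0$. Then
$$\deg_xT_a\le H_xH_\gamma,\qquad \deg_\zeta T_a\le H_x^2,$$
and $T_{a,\zeta}\ne0$ by separability. Consider the nonzero matrix
$$M=\Big(\frac{\partial\gamma_a}{\partial x_i}\Big)_{a,i}=\Big(-\frac{T_{a,x_i}}{T_{a,\zeta}}\Big)_{a,i}.$$
Over the common denominator $T_{1,\zeta}T_{2,\zeta}$, its entries are quotients of sections of
$$\mathcal L=2(H_xH_\gamma)\,H_x+2(H_x^2)\,H_\gamma.$$
By (12) and the Hodge index inequality $H_x^2H_\gamma^2\le(H_xH_\gamma)^2$,
$$H_y\mathcal L\lesssim ed_1^2/Q',\qquad \mathcal L^2\le16(H_xH_\gamma)^2H_x^2\lesssim e^3d_1^2/Q'^2.\tag{13}$$

By (10), $\gamma_a-\gamma_a(D)$ has order at least $Q/Q'$ along $D$. By (9), every entry of $M$ then has order at least $Q/Q'-1-q_0$.

Suppose $Q/Q'\ge2(1+q_0)$. The numerator of a nonzero entry of $M$ then vanishes to order at least $Q/(2Q')$ on each $D\in\mathcal D$. Intersecting its divisor with the nef class $H_y$ gives $|\mathcal D|Q\lesssim ed_1^2$. This contradicts (4) and (5). Hence
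$$Q\lesssim q\le Q.\tag{14}$$
In particular, $q$ is an integer power of $p$ greater than $1$.

### Step 5. The Jacobian is projectively constant on most curves $D$

Let $\Gamma$ be the normalisation, in $k(W)$, of the closure of the image of $(x,\gamma)$ in $\mathbb P^2\times\mathbb P^2$. There is a birational morphism $W\to\Gamma$. It contracts each $D\in\mathcal D$ to a point $o_D$, since $x$ and $\gamma$ are constant on $D$.

The class $\mathcal L$ descends to a nef class on $\Gamma$, and four of its sections define the rational map
$$[M]:\Gamma\dashrightarrow\mathbb P^3.$$
This map has at most $\mathcal L^2$ points of indeterminacy. To see this, let $\Omega$ be the moving part of a general member of the linear system. As $\Gamma$ is normal, the total transform of an indeterminacy point has positive dimension, so $\Omega$ passes through that point. A second general member also passes through all these points, and contains no component of $\Omega$. Their number is thus at most $\mathcal L\cdot\Omega\le\mathcal L^2$.

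Only $O(1)$ curves $D$ share a point $o_D$. By (4), (5), (13) and (14), the curves for which $[M]$ is undefined at $o_D$ have total weight
$$\lesssim Q\mathcal L^2\lesssim e^3d_1^2/r=o(I_1).$$
Discard them. For each remaining $D$, the map $[M]$ is regular at every point of $D\subset W$. It has a constant value there, represented by a nonzero matrix $M_D$.

Choose $a,i$ with $M_{ai}\ne0$, and put
$$\Delta(x)=\operatorname{Res}_\zeta(T_1,T_{1,\zeta})\,\operatorname{Res}_\zeta(T_2,T_{2,\zeta})\,\operatorname{Res}_\zeta(T_a,T_{a,x_i}).$$
This polynomial is nonzero and has degree $O(d_1e^2/r)$. Wherever $\Delta\ne0$ on $W$, the matrix $M$ is regular and nonzero. Only $O(d_1e^2/r)$ $y$-curves lie in $\{\Delta=0\}$. By Lemma 6, they meet the curves of $\mathcal D$ in
$$O\big(d_1^2e^4/r^2+|\mathcal D|\big)=o(I_1)$$
points.

Let $E'$ consist of the points $z\in E\cap S^\circ$ that lie on a curve of $\mathcal D$ and satisfy $C(z)\subset S$ and $\Delta|_{C(z)}\not\equiv0$. By Step 2, the restriction to $S^\circ$ loses only $O(e|\mathcal D|)=o(I_1)$ points. Discard the curves that retain fewer than $\rho(D)/2$ points, together with those points. These curves have total weight $o(I_1)$. Now $|E'|\gtrsim I_1$, and $\sigma$ takes $\gtrsim r$ values on $E'\cap D$ for each remaining $D$.

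### Step 6. The subfield

Let $z\in E'\cap D$. Since $W\to S^\circ$ is étale and $C(z)\subset S$, the curve $C(z)$ lifts to a smooth curve $\widetilde C\subset W$ through $z$. On $\widetilde C$ the coordinate $y$ is constant, and $dx=(1,\sigma)^{\mathsf T}dx_1$ with $dx_1\neq0$.

Take the $q$th root of the identity $f(\gamma^q,y(z))=0$ on $\widetilde C$. This gives a polynomial identity in $\gamma$, whose derivative is
$$d\gamma_2=\sigma(\gamma^q,y(z))^{1/q}\,d\gamma_1.$$
The coefficient here is a regular function on $\widetilde C$. At the generic point of $\widetilde C$, the matrix $M$ is regular and nonzero, and $d\gamma=M\,dx$. Therefore
$$\big(-\sigma(\gamma^q,y)^{1/q},\ 1\big)\,M\binom1{\sigma(x,y)}=0.$$
This equation is homogeneous in $M$, and $[M]$ is regular at $z$. We may thus specialise to $z$, where $\gamma^q=x$ by (11):
$$\big(-\sigma(z)^{1/q},\ 1\big)\,M_D\binom1{\sigma(z)}=0\qquad(z\in E'\cap D).\tag{15}$$

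If $M_D$ had rank one, (15) would allow at most two values of $\sigma(z)$. So $M_D$ is invertible. Thus $\sigma\mapsto\sigma^{1/q}$ agrees on $\sigma(E'\cap D)$ with a Möbius map. Every cross-ratio $\lambda$ of four of these slopes consequently satisfies $\lambda^{1/q}=\lambda$. The slopes lie in $K$, so
$$\lambda\in F:=K\cap\mathbb F_q.$$

Let $h_D$ send three of the slopes to $0,1,\infty$. Remove from $E'\cap D$ the $O(1)$ points sent to $\infty$. Then $h_D(\sigma(E'\cap D))\subset F$. Finally,
$$r\lesssim|F|\le q\le Q\le d_1\lesssim d,\qquad |E'|\gtrsim Id_1/d\gtrsim Ir/d=I^3/(m^2n).\qquad∎$$

## 5. Two bushes and the incidence theorem

**Proof of Theorem 4.** If $V$ is not defined over $K$, take $Z$ to be its intersection with a distinct Galois conjugate. This contains all its $K$-points.

Otherwise apply Lemma 5, and shrink $U$ and $V_0$ so that (A) and (B) hold. Put $Z=V\setminus V_0$. Passing to the image of $E$ in $U$ changes $I,m,n$ by bounded factors. It is enough to prove both assertions for this image. Proposition 8 gives (a).

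For (b) we use the two-bush argument of [BKT, §6]. Regard $E'$ as a bipartite graph on $x$-curves and $y$-curves. It has $O(N)$ vertices and $\gtrsim\eta^3N^{3/2}$ edges. Repeatedly deleting vertices of small degree leaves at least half the edges, with minimum degree $\gtrsim\eta^3N^{1/2}$. By (1), this quantity is large.

Call a walk $D_0,C_0,D,C_1,D_1$ *nondegenerate* if $C_0,C_1$ are not twins and $D$ is a twin of neither $D_0$ nor $D_1$. Choose the edge $DC_0$ first, and then $C_1,D_0,D_1$. Only $O(1)$ choices are forbidden at each stage, so there are $\gtrsim\eta^{12}N^3$ nondegenerate walks. Fix $D_0,D_1$ that are the ends of $\gtrsim\eta^{12}N$ of them.

Now consider all nondegenerate chains of curves in $U$ with these two ends, and let $z_i$ be the point $D_i\cap C_i$. For each chain, relate
$$x(D)\quad\text{to}\quad\big(h_{D_0}(\sigma(z_0)),\ h_{D_1}(\sigma(z_1))\big).$$
This is a constructible relation of bounded complexity.

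The right side leaves $O(1)$ choices for $z_0,z_1$, and hence for $x(D)\in x(C_0)\cap x(C_1)$. Conversely, $x(D)$ leaves $O(1)$ choices for $D$ and for $y(C_i)\in y(D)\cap y(D_i)$, and hence for the whole chain. So the relation is finite-to-finite. The walks in $E'$ relate $\gtrsim\eta^{12}N$ distinct points to $F^2$. ∎

**Proof of Theorem 1.** A complete bipartite subgraph has at most $s(m+n)$ edges. This covers the case $f=0$.

An irreducible subvariety of $\{f=0\}$ of bounded complexity and dimension at most two carries $O(m+n)$ edges. Indeed, if one projection is generically finite on it, this follows by induction on dimension. Otherwise it is a product of two curves, and its edges form a complete bipartite graph.

Let $V$ be a component of $\{f=0\}$. If $V$ is a pseudoplane, apply the preceding paragraph to $Z$ and Theorem 4(a) to the other edges. If (1) holds, we get $I\lesssim\min(m|F|,mn/|F|)$, as required. If $V$ fails to dominate a factor, it is a product, and its edges form a complete bipartite graph.

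In the remaining case, some transcendental $w$ is algebraic over both $k(x)$ and $k(y)$. The curve $c(z)$ from the proof of Lemma 5 is then the locus of $y$ over $\overline{k(w)}$. So $c$ is algebraic over both $k(x)$ and $k(y)$. Outside a proper subvariety of bounded complexity, each vertex therefore occurs with $O(1)$ values of $c$. The vertices occurring with a given $c$ span a complete bipartite graph. Summing over $c$ gives $O(m+n)$ edges. ∎

**Sharpness.** Let $K=\mathbb F_q(t)$, and let $\Pi_j$ be the set of polynomials of degree at most $j$. Take the points $\Pi_1\times\Pi_2$ and the lines $x_2=ax_1+b$ with $(a,b)\in\Pi_1\times\Pi_2$. Here $N=q^5$ and there are $q^7=N^{7/5}$ incidences, whereas $\Phi_K(N,N)=q^6$. So $7/5$ cannot be lowered with a constant independent of the field. For a fixed $q$, a smaller exponent may still hold.

The term $\Phi_K(N,N)$ is attained by lines, up to a constant, over every $K$ whenever $N\le|K|^2$. Let $F$ attain the maximum.

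* If $|F|^2>N$, choose $N$ points and $N$ nonvertical lines of $F^2$ at random. The expected number of incidences is $N^2/|F|$.
* If $|F|^2\le N$, then $N\le|K||F|$, since otherwise $K$ would give a larger term. Take $\lfloor N/|F|^2\rfloor$ disjoint vertical translates of $F^2$ and of its nonvertical lines. These have $\gtrsim N|F|$ incidences.

## 6. The dichotomy

We use the standard properties of $\delta$ from [BB, §2]:

* It is additive: $\delta(ab/B)=\delta(a/bB)+\delta(b/B)$.
* It vanishes on algebraic types.
* A type over a countable set extends to any larger countable set without changing $\delta$.

If every coordinate of a tuple $a$ has $\delta\le1$, then choosing a transcendence basis among the coordinates gives
$$\delta(a/B)\le\operatorname{td}(a/B).\tag{16}$$

**Proof of Theorem 2.** The reduction to a plane follows [H] and [BB].

First, $\operatorname{ccl}(X)$ is coherent. Let $a$ be a tuple from it, algebraic over a tuple $b$ from $X$. Then
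$$\delta(a)+\delta(b/a)=\delta(b)=\operatorname{td}(b)=\operatorname{td}(a)+\operatorname{td}(b/a),$$
and (16) forces $\delta(a)=\operatorname{td}(a)$.

By the usual criterion for modularity of a pregeometry, there are a pair $a$ and a tuple $b$ from $\operatorname{ccl}(X)$ with $\operatorname{td}(a)=2$ and $\operatorname{td}(a/b)=1$, such that no transcendental element of $\operatorname{ccl}(X)$ is algebraic over both $a$ and $b$.

The locus of $a$ over the relative algebraic closure of $K_0(b)$ in $K$ is a geometrically irreducible plane curve. Let $c$ be the tuple of coefficients of its equation, normalised so that one of them is $1$. Put $j=\operatorname{td}(c)\ge1$. We have $\delta(a/c)=1$, by (16) and $\delta(a/b)=1$.

Choose realisations $a^1,\dots,a^j$ of $\operatorname{tp}(a/c)$ with $\delta(a^i/c\,a^{<i})=1$. As long as $c$ is not algebraic over $a^{<i}$, we have $\operatorname{td}(a^i/a^{<i})=2$. Otherwise the curve would be the locus of $a^i$ over the algebraic closure of $K_0(a^{<i})$. Hence
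$$\operatorname{td}(c/a^{\le i})=j-i.$$
It follows that $\delta(c)+j=\delta(a^{\le j})\le2j$. On the other hand, (16) gives
$$\delta(c)=\delta(b)-\delta(b/c)\ge j.$$
So $\delta(c)=j$ and $\delta(a^{\le j})=2j$.

If $j=1$, a transcendental coordinate of $c$ lies in $\operatorname{ccl}(X)$ and is algebraic over both $a$ and $b$. This is excluded, so $j\ge2$.

Let $K_1$ be the relative algebraic closure of $K_0(a^{\le j-2})$ in $K$. Put $x=a^{j-1}$, and let $y$ be a pair of coordinates of $c$ forming a transcendence basis of $K_1(c)$ over $K_1$. Over $K_1$, both $\delta$ and $\operatorname{td}$ take the values $2,2,3$ on $x$, $y$ and $(x,y)$.

The locus $V$ of $(x,y)$ over $K_1$ is a pseudoplane. Indeed, suppose $w$ is transcendental over $K_1$ and algebraic over both $K_1(x)$ and $K_1(y)$. Then our curve is the locus of $x$ over $\overline{K_1(w)}$. This contradicts $\operatorname{td}(c/K_1)=2$.

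By $\aleph_1$-saturation, there is an internal set $E$ of realisations of $\operatorname{tp}(x,y/K_1)$ with $\delta(E)=3$. Its two projections have $\delta\le2$. Make the construction of $Z$ in Theorem 4 over $K_1$. Then $E$ avoids $Z$, since its points are generic on $V$ over $K_1$.

By Łoś's theorem, we can apply Theorem 4 at almost every index, with
$$N=\omega^{2+o(1)},\qquad I=\omega^{3+o(1)},\qquad \eta=\omega^{o(1)}.$$
Part (a) gives an internal subfield $F$ with $\delta(F)=1$. Part (b) gives the correspondence. ∎

## 7. The Elekes–Szabó theorem

We use the one-dimensional case of Hrushovski's group configuration theorem [P, Ch. 5], which holds in every characteristic. Suppose that six elements have total transcendence degree three, and that each of the triples
$$\{a,b,c\},\qquad\{a',b',c\},\qquad\{a,a',w\},\qquad\{b,b',w\}$$
is pairwise independent and has transcendence degree two. Suppose also that any two of the triples together have transcendence degree three. Then the locus of $(a,b,c)$ is group-like.

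**Proof of Theorem 3.** Let $T=|Y\cap(A_1\times A_2\times A_3)|$. By Cauchy–Schwarz, the variety
$$\{(a,a',b,b',c):(a,b,c)\in Y,\ (a',b',c)\in Y\}$$
contains at least $T^2/|A_3|$ points of $A_1^2\times A_2^2\times A_3$. It has dimension three. A subvariety of bounded complexity and dimension at most two contains $O(n^2+n|A_3|)=O(n^{14/5})$ grid points.

Consider the generic point of a three-dimensional component. Both $(a,b,c)$ and $(a',b',c)$ are generic on $Y$, and they are independent over $c$. Put $x=(a,a')$ and $y=(b,b')$. Forgetting $c$ is generically finite onto a hypersurface $V$ that dominates both factors.

Suppose $V$ is not a pseudoplane. Then some transcendental $w$ is algebraic over both $x$ and $y$. Any three of $a,a',b,b'$ are independent, so $w$ is independent of each one of them. The six elements thus form a group configuration, and $Y$ is group-like. This is a contradiction.

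So each such $V$ is a pseudoplane. Theorem 4(a), with both projections of size at most $n^2$, gives
$$T^2/|A_3|\lesssim n^{14/5}+\Phi_K(n^2,n^2).\qquad∎$$
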